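\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Mod}{\mathcal M}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}

\title{Thin instantons between intersecting\\ coassociative submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $C$ and $C'$ be nearby coassociative submanifolds of a $G_2$-manifold which meet along circles. From regular $J$-holomorphic curves bounding these circles we construct instantons with boundary on $C\cup C'$ and edges along $C\cap C'$. We prove a compactness theorem for all thin instantons, singular ones included, and show that near a regular curve there are no others. For an open set of metrics on each knot-surgered $K3$ surface, we deduce that the thin instantons in an extremal class are counted by the Seiberg-Witten invariant. This includes four-manifolds with no symplectic structure.
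\end{abstract}

\tableofcontents

\section{Introduction}

The Floer differential counts holomorphic strips whose ends lie at intersection points of two Lagrangian submanifolds. For nearby Lagrangians, Fukaya and Oh \cite{FO} identified these strips with gradient lines between critical points. In a $G_2$-manifold, strips and Lagrangians are replaced by instantons (associative submanifolds) and coassociative submanifolds. Leung, Wang and Zhu \cite{LWZ}, following \cite{LW}, conjectured that the instantons of small volume between two nearby coassociative submanifolds $C$ and $C'$ are counted by the Seiberg-Witten invariants of $C$. They constructed such instantons from regular $J$-holomorphic curves when $C$ and $C'$ are disjoint. That assumption forces $C$ to be symplectic, and it removes the intersections on which a Floer theory would rest. Their paper ends by asking for a construction without it, and for a converse.

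\bigskip

\textbf{Problem}: Determine the instantons of small volume with boundary on two nearby coassociative submanifolds which intersect.

\bigskip

Let $C_\eps$ be a smooth family of compact coassociative submanifolds of $(M,\Omega)$, with $C_0=C$ and normal velocity $n$. Then $\eta=\iota_n\Omega|_C$ is a closed self-dual form. We assume throughout that $\eta$ vanishes transversely, as it does generically. Its zero set $Z$ is a union of circles, and $C\cap C_\eps$ is a small perturbation of $Z$. On $C\setminus Z$ there is an almost complex structure $J=|n|^{-1}n\times$, which is singular along $Z$.

Taubes \cite{T2} proved that $Z$ bounds a $J$-holomorphic curve of finite energy if $C$ has a nonzero Seiberg-Witten invariant. Cecotti, Gerig and Vafa \cite{CGV} argued on physical grounds that curves ending on $Z$ should describe membranes between $C$ and $C_\eps$. The Fredholm theory of Gayet and Witt \cite{GW} does not cover these membranes, since they have edges. As far as we know, they have been constructed only in product situations, where \cite{FO} applies.

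Let $\fa\in H_2(C,Z;\mathbb Z)$ be a class bounding $Z$. Such classes correspond to spin$^c$ structures $\fs_\fa$. Let $\Mod_\eps(\fa)$ be the set of \emph{all} associative integral currents near $C$ with boundary on $C\cup C_\eps$ and class $\fa$. Admissible and regular curves are defined in Definition \ref{def}.

\begin{theorem}\label{main}
Let $(M,\Omega)$ be a $G_2$-manifold or, more generally, a manifold with a closed $G_2$-structure.
\begin{enumerate}
\item (Theorem \ref{exist}) Every regular admissible $J$-curve $\Sigma$ of index $d$ in the class $\fa$ gives, for all small $\eps$, a $d$-parameter family of embedded instantons in $\Mod_\eps(\fa)$ with edges along $C\cap C_\eps$.
\item (Theorem \ref{compact}) If $\eps_k\to0$ and $A_k\in\Mod_{\eps_k}(\fa)$, then a subsequence converges to a $J$-curve in the class $\fa$. If the limit is regular and admissible, then for large $k$ the terms of this subsequence belong to the family in (1).
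\item (Theorem \ref{bijection}) Suppose that every $J$-curve in the class $\fa$ is admissible and regular of index zero. Then these curves are finite in number, and for small $\eps$ they are in bijection with $\Mod_\eps(\fa)$. The hypothesis is an open condition on the metric of $C$ and the form $\eta$.
\end{enumerate}
\end{theorem}

This gives cases of the conjecture in which $C$ and $C_\eps$ intersect.

\begin{theorem}\label{knot}
Let $\mathcal K$ be a knot of genus $h\ge1$, and let $a_h$ be the coefficient of $t^h$ in its symmetrized Alexander polynomial. Let $C$ be obtained from $K3$ by knot surgery with $\mathcal K$ along an elliptic fibre $T_0$. There is a nonempty open set of pairs $(g,\eta)$ on $C$, with $Z\ne\emptyset$, and a class $\fa$ with $c_1(\fs_\fa)=-2h\,PD[T_0]$, with the following property. Whenever a coassociative family $C_\eps$ induces such a pair, $\Mod_\eps(\fa)$ is a finite set of embedded instantons for small $\eps$, and
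\[
\sum_{A\in\Mod_\eps(\fa)}\operatorname{sign}(A)=\pm SW_C(\fs_\fa)=\pm a_h .
\]
Such families exist in (incomplete) torsion-free $G_2$-manifolds.
\end{theorem}

The signs are those of Morse theory; see Section \ref{sw}. If $|a_h|>1$, then $C$ has no symplectic structure \cite{FS}, so the construction of \cite{LWZ} never applies to $C$.

We do not prove the full conjecture. For classes as in Theorem \ref{main}(3), we reduce it to the four-dimensional problem, posed in \cite{T2}, of expressing $SW_C$ as a count of $J$-curves. Gerig \cite{Ge} solved a version of that problem modulo $2$, but for a different almost complex structure, which has cylindrical ends at $Z$.

The main difficulty is at the edge. There $J$ has no limit and the thickness of the instanton tends to zero. Moreover, the direction in which a curve leaves $Z$ need not vary continuously, and a small deformation moves the discontinuities. So the instanton cannot be expected to be a small normal graph over the curve at the scale of the distance to $Z$. We work instead with surfaces which are close, at each scale, to \emph{some} solution of a flat model. A maximum principle for the model (Lemma \ref{liouville}) gives the estimates for existence. It also prevents arbitrary instantons from degenerating at the edge.

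Some of the tools come from earlier work. Reflection of a thin domain is used for the linearized equation in \cite{FO,LWZ}; we reflect the instanton itself. The convexity of neighbourhoods of $\Omega$-free submanifolds is due to Harvey and Lawson \cite{HL2}. Dilation limits of curves at $Z$ were studied by Taubes \cite{T1} for a standard metric. The count of gradient lines in Section \ref{sw} follows Hutchings and Lee \cite{HuL}. Compactness results for other adiabatic limits are in \cite{CC,Li}.

Section \ref{prelim} contains the definitions and the model. Section \ref{CR} solves the inhomogeneous Cauchy-Riemann equation up to $Z$, and Section \ref{thin} constructs the instantons. Section \ref{proof} completes the proof of Theorem \ref{main}, and Section \ref{sw} proves Theorem \ref{knot}.

\section{Instantons and Curves Bounding the Zero Circles}\label{prelim}

\subsection{Thin Instantons}

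We assume only $d\Omega=0$, and write $\psi=*\Omega$. Along a coassociative submanifold there are orthonormal coframes in which
\begin{equation}\label{forms}
\Omega=\sum_i dy_i\wedge\omega_i-dy_{123},\qquad
\psi=dx_{0123}-\sum_{\rm cyclic}dy_j\wedge dy_k\wedge\omega_i ,
\end{equation}
where $\omega_1=dx_{01}+dx_{23}$, $\omega_2=dx_{02}+dx_{31}$, $\omega_3=dx_{03}+dx_{12}$. A $3$-plane $\xi$ is associative for one of its orientations exactly when $\iota_\xi\psi=0$ \cite{HL1}. The letter $K$ denotes constants independent of $\eps$.

Identify a small closed tubular neighbourhood $\mathcal U$ of $C$ with a disc bundle in the normal bundle, with projection $\pi$. Then $C_\eps$ is the graph of $\eps n_\eps$, where $n_\eps=n+O(\eps)$. A diffeomorphism of $C$ near the identity moves the zeros of $n_\eps$ to $Z$. By transversality, a bundle automorphism $1+O(\eps)$ then takes $n_\eps$ to $n$. We may therefore assume that
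\[
C_\eps=\operatorname{graph}(\eps n),\qquad C\cap C_\eps=Z,
\]
provided that we replace $\Omega$ by a smooth family $\Omega_\eps=\Omega+O(\eps)$ of closed $G_2$-structures. Both $C$ and $C_\eps$ are coassociative for $\Omega_\eps$.

Let $\rho$ be the distance to $Z$ in $C$; it is comparable to $|n|$. A \emph{scale chart} at $x_0\in C\setminus Z$ is obtained as follows. Take a ball whose radius is a small fixed multiple of $\rho(x_0)$, dilate by $1/\rho(x_0)$, and write a normal vector as $\tau n+v$ with $v\perp n$. In the coordinates $(x,\tau,v)\in\R^4\times\R\times\R^2$,
\[
C=\{\tau=0,\ v=0\},\qquad C_\eps=\{\tau=\eps,\ v=0\}.
\]
In these charts, all derivatives of $\Omega_\eps$ are uniformly bounded and $\Omega_\eps-\Omega_0=O(\eps)$. The fibres are orthogonal to $C$ for $\Omega_0$.

A \emph{thin instanton} is an integral $3$-current $A$ in $\mathcal U$, calibrated by $\Omega_\eps$, with $\spt\partial A\subset C\cup C_\eps$. If $M$ is compact, the monotonicity formula shows that every instanton of sufficiently small volume with this boundary condition lies in $\mathcal U$. Let $\partial_1A$ be the projection to $C$ of the part of $\partial A$ on $C_\eps$. Its class in $H_2(C,Z)\cong H_3(\mathcal U,C\cup C_\eps)$ is the \emph{class} of $A$. We say that $A_k$ \emph{converges} to $T$ if $\partial_1A_k\to T$ as currents in $C\setminus Z$.

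The radial primitive of $\Omega_\eps$ vanishes on $C$. On $C_\eps$ it restricts to a closed form $\eps(\eta+O(\eps))$. Hence
\begin{equation}\label{mass}
\mathbf M(A)=\eps\big(\langle\eta,\fa\rangle+O(\eps)\big)\qquad\text{for }A\in\Mod_\eps(\fa).
\end{equation}

\subsection{Admissible Curves}

Near a circle of $Z$, use arc length $\theta$ and normal coordinates $x\in\R^3$. Then
\[
\eta=d\theta\wedge\langle Sx,dx\rangle+*_3\langle Sx,dx\rangle+O(|x|^2),
\]
where $S=S(\theta)$ is symmetric, traceless and invertible \cite{T2}. Orient the circle so that $S$ has eigenvalues $\lambda_1,\lambda_2>0$ and $-\lambda=-\lambda_1-\lambda_2$. Let $E$ be the positive eigenbundle, which may be non-orientable. Write $x=x_E+ze_3$, where $e_3\perp E$ is a local unit vector, and put $r=|x_E|$.

A \emph{$J$-curve} is an integral $2$-cycle $T$ in $C\setminus Z$, with positively oriented $J$-complex tangent planes and finite energy $\int_T\eta$. By \cite{RT}, it is a pseudoholomorphic subvariety with positive integer multiplicities. It has a class $[T]\in H_2(C,Z)$. For a closed $2$-form $\omega=O(\rho)$ we have
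\begin{equation}\label{stokes}
\int_T\omega=\langle\omega,[T]\rangle .
\end{equation}
Indeed, near $Z$ we can write $\omega=d\sigma$ with $\sigma=O(\rho^2)$. If $\chi$ cuts off to $\{\rho\le\delta\}$, then $d(\chi\sigma)=O(\rho)$, so its integral over $T$ tends to zero with $\delta$.

A class $\fa$ \emph{bounds $Z$} if its intersection number with each linking sphere of $Z$ is $1$. The associated spin$^c$ structure satisfies $c_1(\fs_\fa)=c_1(TC,J)+2PD(\fa)$ on $C\setminus Z$ \cite{T2}. We fix such a class.

\begin{definition}\label{def}
A $J$-curve $\Sigma$ in the class $\fa$ is \textbf{admissible} if it is embedded with multiplicity one, and if, as a point of $\Sigma$ tends to $Z$, both $z/|x|$ and the angle between $\partial_\theta$ and $T\Sigma$ tend to zero. Its \textbf{index} is
\[
\ind\Sigma=\chi(\Sigma)+\mu(N,\ell).
\]
Here $N$ is the normal bundle, $\ell$ is the line field on the ends given by rotation in $E$, and $\mu$ is the Maslov index. The curve is \textbf{regular} if its bounded Jacobi fields form a space of dimension $\ind\Sigma$. A Jacobi field is a normal field in the kernel of the linearized Cauchy-Riemann operator, and boundedness refers to the metric of $C$.
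\end{definition}

Near $Z$, the tangent planes of an admissible curve are close to the span of $\partial_\theta$ and $Sx$. The projection to $(\theta,r)$ is therefore an orientation preserving covering there. Its degree is the intersection number with a linking sphere, so $\Sigma$ has one annular end at each circle.

The end may wind around $Z$ any number of times, as in \cite[Example 1.7]{T1}. No limit is required of the direction $x/|x|$. For closed curves, regularity is the usual surjectivity condition.

\subsection{A Simplified Model}

Dilate by $1/s_k$ about points of $Z$, where $s_k\to0$. A subsequence of the dilated structures converges to the model on $\R\times(\R^3\setminus0)$ with flat metric, constant $S$, and
\[
\eta_S=d\theta\wedge\langle Sx,dx\rangle+*_3\langle Sx,dx\rangle,\qquad J_S\partial_\theta=Sx/|Sx| .
\]
If $\gamma(s)=e^{sS}x_0$ is a flow line, then $\R\times\gamma$ is $J_S$-holomorphic.

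\begin{lemma}\label{liouville}
There is $c_*>0$, uniform for $S$ in a compact set, such that the following hold.
\begin{enumerate}
\item Let $T$ be a $J_S$-holomorphic subvariety with $|z|\le c_*r$ wherever $|x|>1$. Then $T$ is a union of surfaces $\R\times\gamma$ with $\gamma\subset E$. The same conclusion holds for a $J_S$-holomorphic graph over $\{r\ge\sigma\}$ with $|z|\le c_*r$ and with $z=0$ on $\{r=\sigma\}$.
\item Every bounded Jacobi field along $\R\times\gamma$, with $\gamma\subset E$, is zero. The same holds on the part $r\ge\sigma$, if the $e_3$-component vanishes on $\{r=\sigma\}$.
\item Two different flow lines in $E$ do not stay a bounded distance apart as $r\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The curve is calibrated by $\eta_S$ in a conformal metric, so it is stationary for the weighted area $\int|Sx|$. Put $\mathcal L=|Sx|\operatorname{div}_T(|Sx|\nabla^T\,\cdot\,)$. The first variation formula gives
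\[
\mathcal LG=|Sx|^2\tr_T\operatorname{Hess}G+\langle S^2x,\nabla G\rangle ,\qquad\text{and in particular}\quad \mathcal Lz=\lambda^2z .
\]
Consider the barrier
\[
B=Q^{\nu/2},\qquad Q=R^2+r^2+\kappa^2\theta^2,\qquad 1<\nu<2 .
\]
First let $x\in E$, and let the tangent plane be spanned by $\partial_\theta$ and $Sx$. Then
\[
\frac{\mathcal LB}{B}\le\nu\Big((2+\kappa^2)\frac{|Sx|^2}{Q}-(2-\nu)\frac{\langle Sx,x\rangle^2}{Q^2}\Big).
\]
Put $\Lambda=\max(\lambda_1,\lambda_2)<\lambda$ and $m=\langle Sx,x\rangle/Q$. For $\nu=1$ and $\kappa=0$, the right side is at most $2\Lambda m-m^2\le\Lambda^2$. So we can fix $\nu>1$, $\kappa>0$ and $\lambda'<\lambda$, independent of $R$, such that on these planes
\begin{equation}\label{barrier}
\mathcal LB\le\lambda'^2B .
\end{equation}

Suppose that $z>0$ somewhere on $T$. The ratio $z/B$ tends to zero at infinity, at the axis, and at the boundary if there is one. So it has a positive maximum $t$ at an interior point. Put $c=\max(c_*,1/R)$. At that point $|z|\le c\sqrt Q$ and $\nabla^Tz=z\nabla^TB/B$, so $|\nabla^Tz|\le2c$.

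We claim that $\mathcal LB<\lambda^2B$ there if $c$ is small. For any plane, $|\mathcal LB|\le K|x|^2B/Q$. This proves the claim if $r^2/Q$ is below a fixed threshold. Otherwise $|z|\le Kcr$, and the tangent plane is complex and almost orthogonal to $e_3$. At points of $\R\times E$, the only complex plane orthogonal to $e_3$ is the span of $\partial_\theta$ and $Sx$. So the claim follows from (\ref{barrier}) by continuity.

Now $z-tB$ has a maximum at which $\mathcal L(z-tB)>0$, which is impossible. At a singular point of $T$, we argue on one branch. Its tangent planes extend continuously, the limiting plane is annihilated by $d(z-tB)$, and the strong maximum principle applies on the parametrizing disc.

The same argument applies to $-z$. Hence $T\subset\R\times E$, and the tangent planes of $T$ are spanned by $\partial_\theta$ and $Sx$.

(2) Write the field as $\xi_1e+\xi_2e_3$, where $e$ is a unit normal to $\gamma$ in $E$ with $J_Se=e_3$. Put $w=|S\gamma|$. Linearizing the condition that the tangent plane be complex gives
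\[
\partial_s\xi_1+w\,\partial_\theta\xi_2=\langle Se,e\rangle\xi_1,\qquad
\partial_s\xi_2-w\,\partial_\theta\xi_1=-\lambda\xi_2 .
\]
Since $\partial_sw/w+\langle Se,e\rangle=\lambda$, it follows that $\mathcal L\xi_2=\lambda^2\xi_2$, where now $\mathcal L=\partial_s^2+w^2\partial_\theta^2$. The function $B'=B+e^{-\lambda s/2}$ is proper, and $\mathcal LB'<\lambda^2B'$. So $\pm\xi_2/B'$ has no positive maximum, and $\xi_2=0$. Then $\xi_1$ is independent of $\theta$. It grows exponentially in $s$ unless it is zero.

(3) Suppose that $|e^{sS}x_0-e^{s'S}x_0'|\le K$, with $s'$ depending on $s\to\infty$. Applying $e^{-sS}$ shows that $x_0$ lies in the closure of the orbit of $x_0'$. Since $x_0\neq0$, it lies on that orbit.
\end{proof}

\section{Cauchy-Riemann Equation up to the Zero Circles}\label{CR}

Fix a regular admissible curve $\Sigma$ of index $d$. Fix also a H\"older exponent $\alpha>0$ smaller than the exponent $\beta$ of Theorem \ref{reg} below.

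\subsection{Tame Sections}

In local frames adapted to $E$, write
\[
x=r(\cos\phi\,e_1+\sin\phi\,e_2+\zeta e_3).
\]
For $r\le r_0$, the curve $\Sigma$ is the graph of a function $(\phi_\Sigma,\zeta_\Sigma)$ of $(\theta,r)$. Extend $r$ to a smooth function on $\Sigma$ which exceeds $r_0$ off these ends. Give $\Sigma$ a metric equal to $r^{-2}(d\theta^2+dr^2)$ on the ends. All derivatives on $\Sigma$ refer to this metric. The norms $\|\cdot\|_\alpha$ and $\|\cdot\|_{1,\alpha}$ are suprema of H\"older norms over unit balls.

The flow lines of $S(\theta)$ in $E$ solve an equation $r\partial_r\phi=V(\theta,\phi)$, with $V$ smooth and periodic in $\phi$. The \emph{defect} of a graph is
\[
\fd(\phi,\zeta)=\big(r\partial_\theta\phi,\ r\partial_r\phi-V(\theta,\phi),\ \zeta,\ \nabla\zeta\big).
\]
Admissibility says that $\fd(\phi_\Sigma,\zeta_\Sigma)\to0$ as $r\to0$. By elliptic regularity, its derivatives tend to zero as well.

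Identify $N$ on the ends with the flat bundle whose local sections are pairs $u=(a,b)$ of increments of $(\phi,\zeta)$. Choose a tubular neighbourhood map $\Psi$, from a neighbourhood of the zero section of $N$ to $C\setminus Z$, which on the ends is
\[
\Psi(\theta,r,a,b)=(\theta,\ r,\ \phi_\Sigma+a,\ \zeta_\Sigma+b).
\]
On the ends we allow \emph{all} $a\in\R$ and small $b$, so $\Psi$ is only a local diffeomorphism there.

Let $N'$ be the restriction to $\Sigma$ of the rank two bundle $n^\perp$ of normal vectors to $C$ orthogonal to $n$. Identify $n^\perp$ along each fibre of $\Psi$ with the fibre of $N'$. On the ends we do this periodically in $a$: the normal vector $n$ corresponds to $Sx+O(|x|^2)$, and the projection of $e_3$ to $n^\perp$ determines a frame.

For a section $u$ of $N$, put $X=\Psi(\cdot,u)$. Let $X_1,X_2$ be its derivatives along a positive orthonormal frame of $\Sigma$. Define a section of $N'^*$ by
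\[
F(u)(v)=r^{-4}\psi(X_1,X_2,n,rv).
\]
By (\ref{forms}), $F(u)=0$ exactly when the tangent planes of $X$ are $J$-invariant. The operator $F$ is a smooth function of the $1$-jet of $u$, with uniformly bounded derivatives as long as $\nabla u$ is bounded. It is elliptic where the tangent plane is close to a complex one. Under dilations at $Z$ it converges to the corresponding operator of the model. The bounded Jacobi fields of $\Sigma$ are the solutions of $DF(0)\xi=0$ with $r|\xi|$ bounded.

On the ends, put $\fd(u)=\fd(\phi_\Sigma+a,\zeta_\Sigma+b)-\fd(\phi_\Sigma,\zeta_\Sigma)$. We call $u$ \emph{$c$-tame} if
\[
\|ru\|_{1,\alpha}+\|\fd(u)\|_\alpha\le c .
\]
For small $c$, the gradient of a $c$-tame section is uniformly bounded in $C^\alpha$. Its tangent planes approach complex planes uniformly as $c\to0$: use the first term where $r\ge\sqrt c$, and the second elsewhere. The component $a$ need not be small near $Z$.

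Put $\Sigma_\delta=\{r\ge\delta\}$, so that $\Sigma_0=\Sigma$. When $\delta>0$, sections on $\Sigma_\delta$ are required to satisfy the boundary condition $b=0$. This condition is totally real. By the Riemann-Roch theorem \cite[Appendix C]{MS}, $DF(0)$ has index $d$ on $\Sigma_\delta$. Finally, choose a linear map $P$ to $\R^d$, built from point evaluations, which is an isomorphism on the bounded Jacobi fields.

\subsection{The A Priori Estimate}

\begin{proposition}\label{key}
There are $c_0,\delta_0,K>0$ such that, for $0\le\delta\le\delta_0$ and $c_0$-tame sections $u,u'$ on $\Sigma_\delta$,
\begin{align}
\|r(u-u')\|_{1,\alpha}&\le K\big(\|r(F(u)-F(u'))\|_\alpha+|P(u-u')|\big),\label{est1}\\
\|r\xi\|_{1,\alpha}&\le K\big(\|r\,DF(u)\xi\|_\alpha+|P\xi|\big).\label{est2}
\end{align}
Here $\xi$ is any section on $\Sigma_\delta$ for which the left side is finite.
\end{proposition}

\begin{proof}
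On concentric balls or half balls $B_1\subset B_2$ we have
\begin{equation}\label{schauder}
\|u-u'\|_{C^{1,\alpha}(B_1)}\le K\big(\|F(u)-F(u')\|_{C^\alpha(B_2)}+\|u-u'\|_{C^0(B_2)}\big).
\end{equation}
To see this, suppose first that $|u-u'|$ is below a small fixed threshold on $B_2$. By tameness, the two $1$-jets are then close. So $\int_0^1DF(u'+t(u-u'))\,dt$ is uniformly elliptic with bounded $C^\alpha$ coefficients, and (\ref{schauder}) is the Schauder estimate. If the threshold is exceeded, (\ref{schauder}) follows from the $C^\alpha$ bound on the gradients.

It remains to bound $m=\sup r|u-u'|$ by the right side of (\ref{est1}). If this is impossible, there are $c_k,\delta_k\to0$ and $c_k$-tame pairs $u_k,u_k'$ for which the right side is $o(m_k)$. Choose points $q_k$ where $r|u_k-u_k'|\ge m_k/2$, and put $r_k=r(q_k)$. We pass to subsequences freely.

If $r_k$ is bounded below, then by (\ref{schauder}) the sections $(u_k-u_k')/m_k$ converge to a nonzero bounded Jacobi field $\xi$ with $P\xi=0$. This contradicts the choice of $P$.

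Suppose that $r_k\to0$, and dilate by $1/r_k$ about the point of $Z$ under $q_k$. The domains converge to a half plane $\{r>0\}$ or $\{r\ge\sigma\}$. The defects tend to zero, so the two graphs converge to surfaces $\R\times\gamma$ and $\R\times\gamma'$ with $\gamma,\gamma'\subset E$.

Put $t_k=m_k/r_k$. These numbers are bounded. Indeed, at the point with the same $\theta$ as $q_k$ and with $r=4r_k$, the gradient bound gives
\[
t_k/2-K\le|u_k-u_k'|\le t_k/4 .
\]
Suppose that $t_k$ has a positive limit. Then the limiting angles $\phi$ and $\phi'$ are different, and $r|\phi-\phi'|$ is bounded. By Lemma \ref{liouville}(3), $\gamma=\gamma'$. So $\phi-\phi'$ is a nonzero constant, which contradicts the bound.

If $t_k\to0$, then by (\ref{schauder}) the sections $(u_k-u_k')/t_k$ converge to a nonzero solution of the linearized model equation along $\R\times\gamma$. It satisfies $r|\xi|\le1$, and its $b$-component vanishes on the boundary. This contradicts Lemma \ref{liouville}(2).

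The proof of (\ref{est2}) is the same, except that only the two linear limits occur.
\end{proof}

We may decrease $c_0$ whenever necessary. In particular we take $c_0\le c_*$.

\subsection{The Inhomogeneous Equation}

\begin{proposition}\label{solve}
For each $c\in(0,c_0)$ there is $\kappa>0$ with the following property. If $\|e\|_\alpha\le\kappa$ and $|p|\le\kappa$, then the equations
\[
F(u)=e,\qquad Pu=p
\]
have a unique $c_0$-tame solution $u(e,p)$ on $\Sigma$, and this solution is $c$-tame.
\end{proposition}

\begin{proof}
We first show that, for small $\kappa$ and $\delta$, every $c_0$-tame solution on $\Sigma_\delta$ is $c$-tame. Otherwise there are counterexamples $u_k$ with $\kappa_k,\delta_k\to0$. Applying (\ref{est1}) with $u'=0$ gives $\|ru_k\|_{1,\alpha}\to0$. So there are unit balls, tending to $Z$, on which $\fd(u_k)$ has $C^\alpha$ norm at least $c/2$.

After dilation, the graphs converge in $C^1_{\rm loc}$ to a $J_S$-holomorphic graph. It has $|\zeta|\le c_*$, and $\zeta=0$ on its boundary. By Lemma \ref{liouville}(1), it is a surface $\R\times\gamma$, described by an angle $\phi_\gamma$. In the dilated coordinates, compare $u_k$ with the local section $(\phi_\gamma-\phi_\Sigma,0)$. Their difference tends to zero in $C^0$, and $F$ of each tends to zero in $C^\alpha$. By (\ref{schauder}), the difference tends to zero in $C^{1,\alpha}$. Hence $\fd(u_k)\to0$ in $C^\alpha$ on these balls, a contradiction.

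Now fix a small $\delta>0$, and consider the equations $F(u)=te$, $Pu=tp$ on the compact surface $\Sigma_\delta$, for $0\le t\le1$. At $t=0$ we have the solution $u=0$. The set of $t$ which admit a $c_0$-tame solution is closed, by the Arzel\`a-Ascoli theorem. By (\ref{est1}) the solution is unique and depends continuously on $t$. So on any interval of solvability starting at $0$, the operator $(DF(u),P)$ has index zero. By (\ref{est2}) it is invertible. Since the solution is $c$-tame with $c<c_0$, the implicit function theorem extends the interval. Thus we reach $t=1$.

Letting $\delta\to0$ gives a $c$-tame solution on $\Sigma$. Uniqueness follows from (\ref{est1}).
\end{proof}

\section{Dirac Equation on Thin 3-manifolds with Edges}\label{thin}

\subsection{The Instanton Equation}

Give $\Sigma\times[0,\eps]$ the product metric, with second coordinate $\tau$. Let $U=(u,v)$ be a section of $N\oplus N'$ over it, with $v=0$ at $\tau=0$ and $\tau=\eps$. It defines a map to $M$,
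\[
Y(q,\tau)=\tau n(X)+r(q)v(q,\tau),\qquad X=\Psi(q,u(q,\tau)),
\]
where the right side is a normal vector at $X$. The two faces are mapped to $C$ and $C_\eps$.

For $W\in N\oplus N'$, let $W^\sharp$ be the derivative of $Y$ with respect to the value of $U$, in the direction $W$. Put
\[
\mathcal F_\eps(U)(W)=r^{-4}\psi_\eps(Y_1,Y_2,Y_\tau,W^\sharp).
\]
The vectors $W^\sharp$ span a complement to the tangent plane of $Y$. So $\mathcal F_\eps(U)=0$ exactly when $Y$ is associative, up to orientation. For the sections considered below, the orientation given by $\partial_\tau$ followed by $T\Sigma$ is the positive one.

Working in scale charts, we see that $\mathcal F_\eps(U)=\Phi(\eps,\tau,j^1U)$, where $\Phi$ has uniformly bounded derivatives as long as $\nabla U$ is bounded. If $u$ is independent of $\tau$, then (\ref{forms}) gives
\begin{equation}\label{adiabatic}
\Phi\big(0,0,j^1(u,0)\big)=(0,F(u))\in N^*\oplus N'^* .
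\end{equation}

We separate a section into its mean over $\tau$ and the remainder. Put $\|f\|_*=\sup|f|+\eps^\alpha[f]_\alpha$. This is the H\"older norm on the domain dilated by $1/\eps$, and
\begin{equation}\label{norms}
\|f\|_*\le\|f\|_\alpha\le\eps^{-\alpha}\|f\|_* .
\end{equation}
Let $\mathcal X$ be the space of triples $w=(u_1,v,h)$, where $\int_0^\eps u_1\,d\tau=0$, $v$ vanishes on both faces, and $h$ is a section of $N'^*$ over $\Sigma$. Its norm is
\[
\|w\|=\eps^{-1}\sup|(u_1,v)|+\|\nabla(u_1,v)\|_*+\|h\|_* .
\]
For a $c_0$-tame section $u$ on $\Sigma$, define
\[
\mathcal G(u,w)=\mathcal F_\eps(u+u_1,v)+(0,h-F(u)).
\]

\subsection{Schauder Estimates}

\begin{lemma}\label{fast}
If $c_0$ and $\eps$ are small, then $\mathcal T_u=D_w\mathcal G(u,0)$ is an isomorphism from $\mathcal X$ onto the sections with finite norm $\|\cdot\|_*$. Its inverse is uniformly bounded. Moreover, $\|rw\|\le K\|r\mathcal T_uw\|_*$.
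\end{lemma}

\begin{proof}
Dilate the domain by $1/\eps$, and freeze the coefficients at a point where the tangent plane of $u$ is complex. Take this plane to be the $(x_0,x_1)$-plane in (\ref{forms}), with $n$ along $y_1$. Use the complex variables $u_1=x_2+ix_3$ and $v=y_3-iy_2$, and put $D=\partial_0+i\partial_1$. After bounded linear changes of variables, the frozen equation on $\R^2\times[0,1]$ is
\begin{equation}\label{dirac}
\partial_\tau u_1-\bar Dv=f_1,\qquad \partial_\tau v+Du_1+h=f_2 .
\end{equation}

Any solution satisfies $\Delta v=\partial_\tau f_2-Df_1$ weakly, with $v=0$ on the faces. This Dirichlet problem has a unique bounded solution, and $\|v\|_{1,\alpha}\le K\|f\|_\alpha$. Here we use the Poincar\'e inequality across the slab, with a slowly varying exponential weight, and \cite[Section 8.11]{GT}.

The first equation and the zero mean condition now determine $u_1$. The expression $\partial_\tau v+Du_1-f_2$ is independent of $\tau$. So the second equation holds, with $h$ the mean of $f_2$. Thus $\partial_\tau u_1$ and $Du_1$ are bounded in $C^\alpha$. The Schauder estimate for $D$ bounds $u_1$ in $C^{1,\alpha}$ on each slice.

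It remains to compare the horizontal gradients on two slices at distance $t$. Replace each by a difference quotient with step $t$, which makes an error $O(t^\alpha)$. The two quotients differ by $O(t^\alpha)$, because $\partial_\tau u_1\in C^\alpha$. Hence (\ref{dirac}) is uniquely solvable with uniform bounds.

For small $c_0$, the tangent planes of $u$ are almost complex. So all the frozen operators are uniformly invertible. In the dilated domain, on a ball of radius $R$, the coefficients of $\mathcal T_u$ differ from the frozen ones by $O((R\eps)^\alpha)$ in $C^\alpha$. Patch the frozen inverses with a partition of unity on $\Sigma$ at scale $R$. The cutoffs do not depend on $\tau$, so they preserve $\mathcal X$. This gives left and right parametrices with errors $O(R^{-1})+O((R\eps)^\alpha)$. Take $R$ large and then $\eps$ small.

Finally, $r\mathcal T_ur^{-1}=\mathcal T_u+O(\eps)$, since $|\nabla\log r|$ and its derivatives are bounded. This gives the weighted estimate.
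\end{proof}

\begin{lemma}\label{reduce}
There is $c_1>0$ such that, for small $\eps$ and every $c_0$-tame $u$, the equation $\mathcal G(u,w)=0$ has a unique solution $w(u)$ with $\|w\|\le c_1$. It satisfies $\|w(u)\|\le K\eps$. Its component $h=H(u)$ satisfies
\begin{equation}\label{H}
\|H(u)\|_\alpha\le K\eps^{1-\alpha},\qquad
\|r(H(u)-H(u'))\|_\alpha\le K\eps^{1-\alpha}\|r(u-u')\|_{1,\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{adiabatic}), $\|\mathcal G(u,0)\|_*\le K\eps$. Also $D_w\mathcal G(u,w)=\mathcal T_u+O(\|w\|)$. So Lemma \ref{fast} and the contraction principle give $w(u)$, with $\|w(u)\|\le K\eps$.

Put $w'=w(u')=(u_1',v',h')$. By (\ref{adiabatic}),
\[
\mathcal G(u,w')=\Phi\big(\eps,\tau,j^1(u+u_1',v')\big)-\Phi\big(0,0,j^1(u,0)\big)+(0,h').
\]
The derivative of this expression with respect to $j^1u$ is $O(\eps)$ in the norm $\|\cdot\|_*$. This holds along the whole segment from $u'$ to $u$, since it uses only bounded gradients. As $\mathcal G(u',w')=0$, we obtain
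\[
\|r\mathcal G(u,w')\|_*\le K\eps\|r(u-u')\|_{1,\alpha}.
\]
On the other hand, $\mathcal G(u,w')=(\mathcal T_u+O(\eps))(w'-w(u))$, where the error is a differential operator with $O(\eps)$ coefficients. The weighted estimate of Lemma \ref{fast} gives $\|r(w(u)-w')\|\le K\eps\|r(u-u')\|_{1,\alpha}$. Now (\ref{H}) follows from (\ref{norms}).
\end{proof}

\subsection{Perturbation Argument}

\begin{theorem}\label{exist}
There is $\kappa>0$ such that, for all small $\eps$ and all $p\in\R^d$ with $|p|\le\kappa$, there is exactly one $c_0$-tame section $u$ with
\[
F(u)=H(u),\qquad Pu=p .
\]
Together with $w(u)$, it defines an instanton $A_\eps(p)\in\Mod_\eps(\fa)$. Away from $Z$, this is a smoothly embedded copy of $\Sigma\times[0,\eps]$ with one face on $C$ and the other on $C_\eps$. Its closure adds the edge $Z$. Moreover, $A_\eps(0)$ converges to $\Sigma$ as $\eps\to0$.
\end{theorem}

\begin{proof}
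Take $\kappa$ from Proposition \ref{solve}, with $c=c_0/2$. The set $\{\|e\|_\alpha\le\kappa\}$ is complete for the metric $\|r(e-e')\|_\alpha$. By (\ref{est1}) and (\ref{H}), the map
\[
e\longmapsto H(u(e,p))
\]
sends this set to itself, and is a contraction with constant $K\eps^{1-\alpha}$. Its fixed point gives $u$. The same two estimates give uniqueness, and the bound $\|ru\|_{1,\alpha}\le K(\eps^{1-\alpha}+|p|)$.

Since $\mathcal G(u,w(u))=0$ and $H(u)=F(u)$, we have $\mathcal F_\eps(u+u_1,v)=0$. Elliptic regularity shows that $Y$ is smooth up to the faces. A point of the image determines $\tau$ and $X$. For fixed $\tau$, the map $X$ is a small normal graph over the compact part of $\Sigma$, and a graph over $(\theta,r)$ on the ends. So $Y$ is an embedding.

The cross section $\{r=\delta\}$ of the image has area $O(\eps\delta)$. Hence the image has finite volume, and the edge contributes nothing to its boundary as a current. Its class is $\fa$, because $X$ is properly homotopic to $\Sigma$.
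\end{proof}

\section{Proof of the Main Theorem}\label{proof}

\subsection{Volume and Height Estimates}

\begin{lemma}\label{volume}
Let $A\in\Mod_\eps(\fa)$. For balls $B_s$ of small radius $s$ centred on $Z$, we have $\mathbf M(A\cap B_s)\le K\eps s^3$. On $\spt A$, the distance to $C$ is at most $K\eps^{1/3}\rho$.
\end{lemma}

\begin{proof}
Near a point of $Z$, trivialize the normal bundle so that $n=x$. Then $C$ and $C_\eps$ are linear subspaces. After a bounded linear change of coordinates, the metric is Euclidean at the origin.

The radial primitive of $\Omega_\eps$ vanishes on both subspaces. On $\partial B_s$ its comass is at most $(1+Ks)s/3$. So, by Stokes' theorem, $m(s)=\mathbf M(A\cap B_s)$ satisfies
\[
m(s)\le(1+Ks)\,\tfrac s3\,m'(s)\qquad\text{for almost every }s .
\]
Thus $e^{Ks}s^{-3}m(s)$ is nondecreasing, and (\ref{mass}) gives the first claim.

Consider a point of $\spt A$ at height $t$ above $C$, with $t$ much larger than $\eps\rho$. A ball about it of radius comparable to $t$ misses $C\cup C_\eps$. By monotonicity, this ball contains mass at least $t^3/K$. By the first claim or by (\ref{mass}), it contains mass at most $K\eps(\rho+t)^3$. Hence $t\le K\eps^{1/3}\rho$.
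\end{proof}

So in every scale chart, $A$ has mass at most $K\eps$ and height at most $K\eps^{1/3}$.

\subsection{Reflection of Instantons}

An integral cycle $R$ is \emph{almost minimizing} for a metric if
\[
\mathbf M(R\llcorner B)\le(1+Ks)\,\mathbf M(R\llcorner B+R')
\]
whenever $B$ is a compact set of small diameter $s$ and $R'$ is an integral cycle supported in $B$. The isoperimetric inequality gives a uniform lower density bound for such cycles. We use the small excess regularity theorem for almost minimizers of elliptic integrands, in the following form.

\begin{theorem}[Bombieri \cite{Bo}, Duzaar-Steffen \cite{DS}]\label{reg}
Let $R_k$ be integral cycles in an open subset of Euclidean space. Suppose that they are almost minimizing, with a uniform constant, for uniformly Lipschitz and uniformly positive metrics. Suppose that they converge, together with their mass measures, to a smooth submanifold with multiplicity one. Then over compact subsets, $R_k$ is for large $k$ a graph which is uniformly bounded in $C^{1,\beta}$. Here $\beta>0$ is a fixed exponent.
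\end{theorem}

\begin{lemma}\label{local}
Let $\eps_k\to0$ and $A_k\in\Mod_{\eps_k}(\fa)$. Take scale charts whose centres are fixed or tend to $Z$. After passing to a subsequence, there is an integral cycle $T$, holomorphic for the limiting almost complex structure, with the following properties.
\begin{enumerate}
\item $\partial_1A_k\to T$ as currents.
\item $\spt A_k\to\spt T$ locally in the Hausdorff sense.
\item If $T$ is smooth with multiplicity one, then over compact subsets $A_k$ is the graph over $T\times[0,\eps_k]$ of a displacement $(u_k,v_k)$ which tends to zero in $C^{1,\alpha}$.
\end{enumerate}
\end{lemma}

The H\"older norm in (3) is that of the scale chart, without dilation by $1/\eps_k$.

\begin{proof}
We drop the index $k$, put $y=(\tau,v)$, and shrink the chart when necessary.

\emph{Step 1: confinement.} The kernel of $dy$ is almost coassociative, so it contains no associative plane. Hence $\sum_i|\nabla^\xi y_i|^2$ is bounded below on associative planes $\xi$. There is therefore a fixed $c>0$ such that, if $|y_0|\le2c$, the Hessian of
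\[
G=|y-y_0|^2-c|x-x_0|^2
\]
has positive trace on all associative planes near $\{y=0\}$.

Take $y_0=(\eps/2,-c\omega)$, where $\omega\in\R^2$ is a unit vector. Then $G\le|y_0|^2$ on $C\cup C_\eps$. Since the height of $A$ tends to zero, the same inequality holds on $\spt A$ where $|x-x_0|$ equals a fixed small radius. Away from its boundary $A$ is stationary. Testing the first variation with $\chi(G)\nabla G$, where $\chi\geq0$ is nondecreasing and supported in $(|y_0|^2,\infty)$, shows that $G\le|y_0|^2$ inside this radius. At $x=x_0$ this reads $|v|^2+2c\langle v,\omega\rangle\le\tau(\eps-\tau)$. As $x_0$ and $\omega$ are arbitrary,
\begin{equation}\label{spindle}
0\le\tau\le\eps,\qquad |v|\le K\tau(\eps-\tau)\qquad\text{on }\spt A .
\end{equation}

\emph{Step 2: reflection.} Put $y^j=(j\eps,0)$ for $j=0,1$. Along the face $\{y=y^j\}$, the orthogonal complement of the tangent space is the graph $\dot x=\eps\,b_j(x)\dot y$, where $b_j$ has bounded derivatives. Replace $x$ by
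\[
x-\eps\sum_j\chi_j(\tau/\eps)\,b_j(x)(y-y^j),
\]
where $\chi_j$ is $1$ near $j$ and $0$ near $1-j$. On $\{|y|\le2\eps\}$, this change is $O(\eps)$-close to the identity in $C^1$, and it is bounded in $C^2$. Afterwards $\Omega_\eps$ is still uniformly Lipschitz there, and the fibres are orthogonal to both faces.

Let $\Gamma$ be the group generated by the reflections $y\mapsto2y^j-y$. By (\ref{forms}), each of them sends $\Omega_\eps$ to $-\Omega_\eps$ at the points of its fixed face. Let $\operatorname{sgn}$ be the character of $\Gamma$ which is $-1$ on both reflections, and put
\[
\tilde A=\sum_{\gamma\in\Gamma}\operatorname{sgn}(\gamma)\,\gamma_\#A .
\]
The boundaries cancel in pairs, so $\tilde A$ is a cycle. Its mass is locally bounded: a unit interval in $\tau$ meets $O(1/\eps)$ copies of $A$, each of mass $O(\eps)$.

The images of the region (\ref{spindle}) meet only along the faces. On their union, the forms $\operatorname{sgn}(\gamma)\gamma_*\Omega_\eps$ fit together to a continuous $G_2$-form $\tilde\Omega$. It is within $O(\eps)$ of the form $\bar\Omega(x)=\Omega_0(x,0)$, which does not depend on $y$.

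The form $\tilde\Omega$ is uniformly Lipschitz. For points in adjacent copies, compare both values with the value on the common face, using (\ref{spindle}). For points in copies further apart, the distance is at least $\eps$, and we compare with $\bar\Omega$. Extend the metric of $\tilde\Omega$ to a uniformly Lipschitz metric on a neighbourhood.

Let $B$ be a set of diameter $s$ containing a point $q$ of $\spt\tilde A$. On $B$, the constant form $\tilde\Omega(q)$ has comass at most $1+Ks$. On the tangent planes of $\tilde A$ in $B$, its value is at least $1-Ks$. Since it is closed, $\tilde A$ is almost minimizing.

\emph{Step 3: the limit.} By the Federer-Fleming theorem, a subsequence of the $\tilde A_k$ converges to an integral cycle. The limit lies in $\{v=0\}$. It is invariant under translations in $\tau$, because $\tilde A_k$ has period $2\eps_k$. So it has the form $\R\times T$.

Write $\bar\Omega$ also for the limit of these forms. For a test function $\chi\ge0$,
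\[
\|\tilde A_k\|(\chi)=\tilde A_k(\chi\tilde\Omega_k)\longrightarrow(\R\times T)(\chi\bar\Omega)\le\|\R\times T\|(\chi).
\]
By lower semicontinuity of mass, equality holds. Thus the mass measures converge, and $\R\times T$ is calibrated by $\bar\Omega$. The latter means that $T$ is holomorphic.

For a compactly supported $2$-form $\omega$ in the variable $x$, Stokes' theorem gives
\[
\partial_1A_k(\omega)=\eps_k^{-1}A_k\big(d(\tau\omega)\big)=\eps_k^{-1}A_k(d\tau\wedge\omega)+O(\eps_k)\longrightarrow T(\omega).
\]
This proves (1). Part (2) follows from the lower density bound for $\tilde A_k$.

For (3), apply Theorem \ref{reg} to $\tilde A_k$, restrict to $0\le\tau\le\eps_k$, and undo the change of coordinates. The resulting graphs are bounded in $C^{1,\beta}$ and tend to zero in $C^1$. By interpolation they tend to zero in $C^{1,\alpha}$.
\end{proof}

\subsection{Compactness and Uniqueness}

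\begin{theorem}\label{compact}
Let $\eps_k\to0$ and $A_k\in\Mod_{\eps_k}(\fa)$. A subsequence converges to a $J$-curve in the class $\fa$. If $A_k$ converges to a regular admissible curve $\Sigma$, then for large $k$ we have $A_k=A_{\eps_k}(p_k)$, where $p_k\to0$.
\end{theorem}

\begin{proof}
Lemma \ref{local} and a diagonal argument give a limit $T$ on $C\setminus Z$. By Step 3 of its proof and (\ref{mass}), the energy of $T$ is at most $\langle\eta,\fa\rangle$.

To find its class, remove a thin tubular neighbourhood of $Z$. The function $\tau$ is defined over the rest of $C$. By the coarea inequality, we can choose slices of $A_k$ by $\tau$ whose projections have bounded mass there. They differ from $\partial_1A_k$ by boundaries of integral currents of mass $O(\eps_k)$. So they converge to $T$ in the flat norm, and $[T]=\fa$.

Now let the limit be $\Sigma$. Lemma \ref{local}(3) describes $A_k$ over compact subsets of $C\setminus Z$. We must control it at all scales near $Z$.

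Choose $r_1$ such that $|z|\le c_*r/2$ on $\Sigma\cap\{|x|\le r_1\}$. Call a point of $\pi(\spt A_k)$ \emph{bad} if $|x|\le r_1$ and $|z|>c_*r$. Suppose that there are bad points for infinitely many $k$. Let $s_k$ be the supremum of $|x|$ over them. By Lemma \ref{local}(2), $s_k\to0$. Choose a bad point with $|x|\ge s_k/2$, and dilate by $1/s_k$ about the nearest point of $Z$.

By Lemma \ref{local}, a subsequence converges to a $J_S$-holomorphic subvariety. It satisfies $|z|\le c_*r$ for $|x|>1$. It also contains a point with $|x|\ge1/2$ and $|z|\ge c_*r$, hence with $z\ne0$. This contradicts Lemma \ref{liouville}(1). So there are no bad points for large $k$.

Next, dilate about any sequence of points of $Z$, at any scales tending to zero. By Lemma \ref{liouville}(1), each limit is a sum of surfaces $\R\times\gamma$ with $\gamma\subset E$, with positive multiplicities. Each such surface has intersection number $1$ with a linking sphere, and so does $\fa$. Hence the limit is a single surface with multiplicity one, and Lemma \ref{local}(3) applies to it.

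The centres and scales were arbitrary. It follows that, for large $k$, the instanton $A_k$ is a graph over $(\theta,r,\tau)$ on the whole of each end. As $k\to\infty$ and $r\to0$, its defect, its $\tau$-derivative and $\nabla v$ tend to zero in $C^\alpha$. By Lemma \ref{volume}, $A_k$ has no mass over $Z$ itself.

Near $r=r_0$ the graph is close to $\Sigma$. So the difference of the angles lifts to a real valued component $a$ on the whole end, and $|a|\le K(1+|\log r|)$. Thus $A_k$ is given by a section $(u_k+u_{1,k},v_k)$, where $u_k$ is the mean over $\tau$. Combining the estimates near $Z$ with those on compact sets, we find that $u_k$ is $c_k$-tame with $c_k\to0$, and that
\[
\|\nabla(u_{1,k},v_k)\|_\alpha+\|F(u_k)\|_\alpha\longrightarrow0 .
\]
Also $|(u_{1,k},v_k)|\le\eps_k\sup|\partial_\tau(u_{1,k},v_k)|$. So $w_k=(u_{1,k},v_k,F(u_k))$ tends to zero in $\mathcal X$.

Since $A_k$ is associative, $\mathcal G(u_k,w_k)=0$. By Lemma \ref{reduce}, $w_k=w(u_k)$, and therefore $F(u_k)=H(u_k)$. The uniqueness in Theorem \ref{exist} gives $A_k=A_{\eps_k}(Pu_k)$.
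\end{proof}

\subsection{The Correspondence}

We call $\fa$ \emph{regular for $(g,\eta)$} if every $J$-curve in the class $\fa$ is admissible and regular of index zero. Pairs $(g,\eta)$, with $\eta$ closed and self-dual for $g$, are given the $C^\infty$ topology.

\begin{theorem}\label{bijection}
Suppose that $\fa$ is regular for $(g,\eta)$. Then it contains finitely many $J$-curves, and for small $\eps$ the map $\Sigma\mapsto A_\eps(0)$ is a bijection from these curves to $\Mod_\eps(\fa)$. The class $\fa$ is also regular for all nearby pairs $(g',\eta')$, and the curves for nearby pairs correspond bijectively.
\end{theorem}

\begin{proof}
Let $(g_k,\eta_k)\to(g,\eta)$. After applying diffeomorphisms which tend to the identity, we may assume that each $\eta_k$ vanishes exactly on $Z$. Let $T_k$ be $J_k$-curves in the class $\fa$. Their energies are bounded, by (\ref{stokes}).

The volume estimate of Lemma \ref{volume} has the analogue $\int_{T_k\cap B_s}\eta_k\le Ks^3$; compare \cite{T1}. Indeed, take coordinates in which $Z$ is a line and the metric is Euclidean at the origin. Then $\eta_k(tq)=t\eta_k(q)+O(\rho s)$ for $q\in B_s$ and $0\le t\le1$. So the radial primitive of $\eta_k$ has length at most $(1+Ks)s/3$ times the pointwise comass of $\eta_k$. Formula (\ref{stokes}), applied to the differential of a cutoff times this primitive, gives the same differential inequality as before.

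In scale charts, the $T_k$ minimize area for conformal metrics with bounded geometry. So the conclusions of Lemma \ref{local} hold for them, by the Federer-Fleming theorem, monotonicity and Theorem \ref{reg}. The proof of Theorem \ref{compact} now applies. It shows that a subsequence converges to a $J$-curve $\Sigma$ in the class $\fa$, and that $T_k$ is the graph of a $c_k$-tame section over $\Sigma$, with $c_k\to0$.

First take $(g_k,\eta_k)=(g,\eta)$. Then (\ref{est1}) gives $T_k=\Sigma$ for large $k$. So there are finitely many curves. The bijection with $\Mod_\eps(\fa)$ follows from Theorems \ref{exist} and \ref{compact}.

For a nearby pair $(g',\eta')$, the difference $J'-J$ is small with all derivatives in scale charts. Write the $J'$-holomorphic equation over $\Sigma$ as $F'(u)=0$, with $F'$ close to $F$. Then $H=F-F'$ satisfies (\ref{H}) with a small constant in place of $K\eps^{1-\alpha}$. The contraction in Theorem \ref{exist} gives exactly one tame $J'$-curve $\Sigma'$ over each $\Sigma$. By the compactness just proved, there are no other $J'$-curves in the class $\fa$.

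The curve $\Sigma'$ is embedded. Its dilation limits at $Z$ satisfy the hypothesis of Lemma \ref{liouville}(1) for the matrix of $\eta'$, so $\Sigma'$ is admissible. Its index is zero, because the line fields $\ell$ for the two pairs are close. Finally, a bounded Jacobi field of $\Sigma'$ has $\|r\xi\|_{1,\alpha}<\infty$, by Schauder estimates. It vanishes by (\ref{est2}), since $DF'(u)$ is close to $DF(u)$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Relationships to Seiberg-Witten Invariants}\label{sw}

We prove Theorem \ref{knot}. By Theorem \ref{bijection}, the main task is to find one pair $(g,\eta)$ for which $\fa$ is regular, and to count its curves.

\subsection{A Self-dual Form on the Knot Surgery}

Let $Y$ be the zero surgery on $\mathcal K$, and let $\hat F\subset Y$ be a capped Seifert surface of genus $h$. Let $\mu$ be the core of the surgery solid torus. Choose a Morse function $f:Y\to\R/\mathbb Z$ with $f^{-1}(0)=\hat F$, which restricts to a diffeomorphism on $\mu$. We may arrange that it has $m\ge1$ critical points of index one on the level $1/3$, $m$ of index two on the level $2/3$, and no others.

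All the levels are connected. So every regular point lies on a closed curve along which $df>0$. By Calabi's theorem \cite{Ca}, $df$ is then harmonic for some metric. Put $\sigma=*df$. We may replace $\sigma$ by any closed form which agrees with it near the critical points and has $df\wedge\sigma>0$ elsewhere, because such a form is $*df$ for another metric. We make two changes of this kind.

First, on a tube $\mu\times D^2$ with coordinates $(f,x_1,x_2)$, write $\sigma=d\vartheta$. Replace $\sigma$ by
\[
\sigma-d(\chi\vartheta)+R\,\chi'\,dx_1\wedge dx_2 .
\]
Here $\chi,\chi'\ge0$ are cutoff functions on $D^2$, with $\chi=1$ near the origin and $\chi'=1$ on $\spt\chi$, and $R$ is large. Now $\sigma$ is a constant area form on the normal discs near $\mu$.

Second, we alter $\sigma$ near the level $1/2$, away from $\mu$, by suspending a small Hamiltonian isotopy of that level. This makes the ascending circles of the index one points transverse to the descending circles of the index two points.

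Give $S^1\times Y$ the product metric, with a circle of length $L$. The form $\eta=d\theta\wedge df+\sigma$ is closed and self-dual. It vanishes transversely on $S^1\times\operatorname{Crit}(f)$.

On an elliptic $K3$ surface, start with a K\"ahler form. Deform it near the regular fibre $T_0$ to a product, by Thurston's method, after adding a large multiple of an area form from the base. Denote the pull-back of this multiple also by $\sigma$. Choose a compatible almost complex structure for which the fibres are holomorphic, and choose $L$ to be the area of a fibre.

Form the symplectic sum \cite{Go} along $T_0$ and $S^1\times\mu$, identifying annuli in the normal discs by an area preserving map. The result is the knot surgery manifold $C$ of \cite{FS}. The forms $\eta$ and $\sigma$ both extend over $C$. Choose $J$ on the gluing region to be a product, and choose a metric $g$ compatible with $\eta$ and $J$ which is the product metric on the $S^1\times Y$ side.

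The closed form $\sigma$ is $O(\rho)$, and it is nonnegative on complex planes. Away from the critical points of the elliptic fibration, it vanishes on just one complex plane at each point. This is the tangent plane of the fibre on the $K3$ side, and the span of $\partial_\theta$ and $\nabla f$ on the other side.

Let $W$ be $Y$ cut along $\hat F$. Choose arcs in $W$, away from the tube, which join the index one points to the index two points in pairs. Let $\fa$ be the class of $S^1$ times their union. It bounds $Z$. It is independent of the arcs, because a cycle disjoint from $\hat F$ is null-homologous in the knot exterior. We have
\[
\langle\sigma,\fa\rangle=0,\qquad\langle\eta,\fa\rangle=Lm/3 .
\]

\subsection{Counting the Curves}

Let $T$ be a $J$-curve in the class $\fa$. By (\ref{stokes}), $\int_T\sigma=0$. So each component of $T$ is either contained in a fibre, or is the product of $S^1$ with a gradient line of $f$. By finite energy, each such line is closed or joins two critical points.

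Since $\fa$ bounds $Z$, at each index one point the outgoing lines outnumber the incoming ones by one, counted with multiplicity. At each index two point the reverse holds. So there is an outgoing line at each of the $m$ points of index one, and each has energy at least $L/3$. These lines exhaust the energy of $T$. Therefore
\[
T=S^1\times(\gamma_1\cup\dots\cup\gamma_m),
\]
where the $\gamma_i$ are gradient lines in $W$ which match the index one points with the index two points bijectively. Conversely, each such matching gives a curve in the class $\fa$.

These curves are embedded with multiplicity one. Each $\gamma_i$ approaches its endpoints inside the two-dimensional invariant manifolds, which are tangent to $E$. So the curves are admissible. Their components are annuli, and $\ell$ is independent of $\theta$, so they have index zero.

To check regularity, use arc length $l$ on $\gamma_i$, and put $w=|df|$. Let $B$ be the Hessian of $f$ on the normal plane. Since $f$ is harmonic, $\tr B=-w'$. Jacobi fields satisfy
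\[
\nabla_l\xi=J\partial_\theta\xi+w^{-1}B\xi .
\]
Using $JB+BJ=(\tr B)J$ and integrating by parts in $\theta$, we obtain
\[
\frac{d}{dl}\Big(w\oint\langle\xi,J\partial_\theta\xi\rangle\,d\theta\Big)=2w\oint|\partial_\theta\xi|^2\,d\theta .
\]
Each real Fourier mode of a bounded Jacobi field is again a bounded Jacobi field. For a single mode, the quantity in parentheses tends to zero at both ends, because $w$ does. Hence $\partial_\theta\xi=0$. Then $\xi$ is a bounded solution of the linearized gradient flow normal to $\gamma_i$, and it vanishes by transversality. Thus $\fa$ is regular for $(g,\eta)$.

As in \cite{HuL}, give a matching the sign of its permutation times the product of the Morse signs of its lines. Transfer these signs to nearby pairs, and to instantons, by the bijections of Theorem \ref{bijection}. The sum of the signs is the determinant of the Morse boundary map
\[
C_2(W,\hat F)\longrightarrow C_1(W,\hat F),
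\]
where $\hat F$ is the lower boundary of $W$. The cokernel $H_1(W,\hat F)$ is also presented by a Seifert matrix of $\mathcal K$. So the determinant is $\pm a_h$.

\subsection{The Seiberg-Witten Invariant and the Ambient Manifold}

The class $c_1(\fs_\fa)$ vanishes on the $K3$ side. The second homology of $S^1$ times the knot exterior is generated by $[T_0]$. So $c_1(\fs_\fa)$ is a multiple of $PD[T_0]$.

To find the multiple, consider the sum of $\hat F$ with a section of the elliptic fibration. This surface meets $T_0$ once, and it misses $Z$ and our representative of $\fa$. The formula for the first Chern class of a symplectic sum shows that $c_1(\fs_\fa)$ evaluates on it to $\chi(\hat F)+0-2=-2h$. Hence $c_1(\fs_\fa)=-2h\,PD[T_0]$.

Fintushel and Stern \cite{FS} proved that the Seiberg-Witten polynomial of $C$ is $\Delta_{\mathcal K}(t)$, with $t=\exp(2[T_0])$. So $SW_C(\fs_\fa)=\pm a_h$. Together with Theorem \ref{bijection}, this proves the formula in Theorem \ref{knot} for all pairs near $(g,\eta)$.

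It remains to produce torsion-free examples. The manifold $C$ is a homotopy $K3$ surface. So $\Lambda^2_+$ has $w_2=0$ and $p_1=0$, and it is trivial. Choose a real analytic metric $g'$ close to $g$. The projection $\eta'$ of $\eta$ to the self-dual harmonic forms of $g'$ is close to $\eta$.

By Bryant's theorem \cite{Br}, a closed real analytic Riemannian four-manifold with trivial $\Lambda^2_+$ embeds isometrically as a coassociative submanifold of a torsion-free $G_2$-manifold. By McLean's theorem \cite{Mc}, $\eta'$ is the velocity of a coassociative family $C_\eps$. This completes the proof of Theorem \ref{knot}. \qed

\bigskip

For example, the knot $5_2$ has $\Delta_{\mathcal K}=2t-3+2t^{-1}$. The corresponding $C$ is not symplectic, and for all small $\eps$ there is an even number, at least two, of instantons in $\Mod_\eps(\fa)$.

Three questions remain for the general conjecture. The first is whether, for a generic metric, all curves in a class of expected dimension zero behave admissibly along $Z$. The second is how to count the instantons near multiply covered components when $Z\neq\emptyset$. The third is Taubes' counting problem for the almost complex structure of the metric. The first and third concern only the four-manifold $C$.

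\end{document}
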